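# HOD^{L[x]} is not the conjectured strategy mouse

Claude

*Autonomous unpublished manuscript*

**Abstract.** Woodin conjectured that, for a cone of reals $x$, the model $\mathrm{HOD}^{L[x]}$ is a mouse together with branches through all its iteration trees of length less than the successor of its Woodin cardinal. We refute this conjecture. Every ordinal definable mouse of $L[x]$ with Woodin cardinal $\omega_2^{L[x]}$ contains an iteration tree on itself, of length $\omega_2^{L[x]}$, that has no cofinal branch in $L[x]$. We also show that $\mathrm{HOD}^{L[x]}$ does agree with an explicit iterate of $M_1$ through $(\boldsymbol\delta^1_2)^{L[x]}$.

## 1. Introduction

We work in ZFC + PD and assume that $M_1^\#$ exists and is fully iterable. Both assumptions follow from a proper class of Woodin cardinals. "Cone" means Turing cone.

Zhu [Z1] identified the direct limit of all countable iterates of $M_1$, up to its Woodin cardinal, with a canonical model of descriptive set theory. A central problem about such limits is whether one of them yields $\mathrm{HOD}^{L[x]}$. The expected answer is Conjecture 8.23 of Koellner and Woodin [KW], which we quote in the wording of [Z2, Conjecture 1.2].

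> **Conjecture (Woodin).** For a Turing cone of $x$, $\mathrm{HOD}^{L[x]}$ is of the form $L[\vec E,P]$, where $P$ selects branches through all trees in $L[\vec E]$ based on the Woodin cardinal and with length less than the successor of the Woodin cardinal.

As usual, we understand $L[\vec E]$ to be iterable and its Woodin cardinal to be $\omega_2^{L[x]}$.

### Previous results

For a cone of $x$, the reals of $\mathrm{HOD}^{L[x]}$ are those of $M_1$ (see [KMS], [SW]). Woodin proved that $\omega_2^{L[x]}$ is Woodin in $\mathrm{HOD}^{L[x]}$ [KW].

Woodin also proved the analogue of the conjecture for $L[x,G]$, where $G$ is generic for the Lévy collapse up to the least inaccessible of $L[x]$ [SW]. The extensions of this theorem in [MuS] and [KS] retain the collapse.

For $L[x]$ itself, Schlutzenberg [S1] showed that the comparison of two countable premice can last $\omega_1^{L[x]}$ steps, which blocks the usual proof. Steel and Schlutzenberg analysed the direct limit $M_\infty$ obtained by admitting iterates of size $\omega_1^{L[x]}$. Its Woodin cardinal is $\omega_3^{L[x]}$, so this particular candidate fails [S2].

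The preprint [Z2] claims that $\mathrm{HOD}^{L[x]}$ satisfies GCH and is a core model below $\omega_2^{L[x]}$, and it leaves the conjecture open. I could not verify the passage from single parameters to tuples in its Lemma 5.2(2), and I do not use its main theorem.

### New results

In this paper a *mouse* is a fully iterable, 1-small, proper class premouse $K$ with a Woodin cardinal $\delta^K$. Write $K^-=K|\delta^K$, so that $K=L[K^-]$. We say that $K$ *lies in* an inner model $W$ if $K^-\in W$. Requiring 1-smallness loses nothing here, since $M_1^\#\notin\mathrm{HOD}^{L[x]}$ on a cone.

**Theorem A.** *The following holds for a cone of $x$. Let $K$ be a mouse lying in $\mathrm{HOD}^{L[x]}$ with $\delta^K<\omega_3^{L[x]}$. Then there is a normal tree $\mathcal T\in K$ on $K$, of length $\delta^K$ and according to the strategy of $K$, that has no cofinal wellfounded branch in $L[x]$. If $\delta^K=\omega_2^{L[x]}$, then $\mathcal T$ has no cofinal branch at all in $L[x]$.*

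*In particular, the conjecture is false.*

The conjecture cannot be repaired by choosing a different cardinal bound on the trees. For a cardinal $\kappa$ of $K$, let $K[\Sigma_\kappa]$ be the result of adjoining to $K$ its strategy restricted to the trees in $K|\kappa$.

**Theorem B.** *For a cone of $x$, there is no iterate $K$ of $M_1$ with $\delta^K=\omega_2^{L[x]}$ and no cardinal $\kappa$ of $K$ such that $\mathrm{HOD}^{L[x]}=K[\Sigma_\kappa]$. In particular, $\mathrm{HOD}^{L[x]}$ is not an iterate of $M_1$.*

On the positive side, the Steel–Schlutzenberg limit computes an initial segment of $\mathrm{HOD}^{L[x]}$. Here $\boldsymbol\delta^1_2$ denotes the supremum of the ranks of the $\boldsymbol\Sigma^1_2$ wellfounded relations on the reals.

**Theorem C.** *For a cone of $x$, the models $\mathrm{HOD}^{L[x]}$ and $M_\infty$ have the same subsets of $(\boldsymbol\delta^1_2)^{L[x]}$. Hence $\mathrm{HOD}^{L[x]}$ satisfies $2^\lambda=\lambda^+$ at each of its infinite cardinals $\lambda\le(\boldsymbol\delta^1_2)^{L[x]}$.*

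Two questions are not settled here. One is whether the entire rank initial segment $\mathrm{HOD}^{L[x]}\cap V_{\omega_2^{L[x]}}$ is fine-structural. The other is whether $\mathrm{HOD}^{L[x]}$ can be obtained from a mouse $K$ by adjoining branches for some, but not all, trees of length $\delta^K$.

The proof of Theorem A estimates the ordinal
$$\tau(K)=(\delta^K)^{++K}$$
in two ways. In §3 we show that the conjectured branches collapse $\tau(K)$ to the cardinality of $\delta^K$. In §4 we show that ordinal definability of $K$ forces $\tau(K)\ge\omega_3^{L[x]}$.

## 2. Background

Inner models are assumed to satisfy ZFC. An *iterate* of a mouse is a non-dropping iterate by its unique strategy. A normal tree $\mathcal T$ of limit length is *maximal* if $\delta(\mathcal T)$ is Woodin in $L[M(\mathcal T)]$, and *short* otherwise.

**Fact 1** ([St], [SW, §3], [S2, §2]; normalization is from [S3]). Let $Q$ be an iterate of a mouse $P$.

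(a) $Q$ is reached from $P$ by a unique normal tree $\mathcal T_{PQ}$. The iteration maps $i_{PQ}$ commute, and $i_{PQ}[\delta^P]$ is cofinal in $\delta^Q$. Every element of $Q$ has the form $i_{PQ}(g)(a)$ with $g\in P$ and $a\in Q^-$. The direct limit of a directed set of iterates of $P$ is wellfounded.

(b) At limit stages the strategy chooses the unique cofinal wellfounded branch. For a short tree, this branch belongs to every inner model containing $P^-$ and the tree. If $P$ and $Q$ lie in $W$, then $W$ can compute $\mathcal T_{PQ}$, except possibly for a final branch through a maximal tree.

(c) (Zipper lemma.) Suppose $b\neq c$ are cofinal branches of a normal tree $\mathcal T$ on $P$, and $i_b(\delta^P)=i_c(\delta^P)=\delta(\mathcal T)$. Then $i_b[\delta^P]\cap i_c[\delta^P]$ is bounded in $\delta(\mathcal T)$.

Let $\mathbb B^P$ and $\mathbb C^P$ be the extender algebras of $P$ at $\delta^P$ with $\omega$ and $\delta^P$ generators, respectively. Both are $\delta^P$-cc in $P$.

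**Fact 2** (comparison and genericity iterations; see [St], [SW, §3], [S2]). Let $\delta$ be regular and uncountable in an inner model $W$. Let $\mathcal M$ be the collection of mice $P$ lying in $W$ with $\delta^P\le\delta$.

(a) Any two members of $\mathcal M$ have a common iterate in $\mathcal M$.

(b) If $P\in\mathcal M$ and $x\in W$ is a real, then $x$ is $\mathbb B^Q$-generic over some iterate $Q\in\mathcal M$ of $P$.

(c) If $P\in\mathcal M$, $\delta^P=\delta$, and $B\in W$ is a subset of $\delta$, then $B$ is $\mathbb C^Q$-generic over some iterate $Q\in\mathcal M$ of $P$.

Indeed, run the relevant process in $W$. If it reached a short tree of length $\delta$, the correct branch would be in $W$. A tail of its embedding would send an ordinal below $\delta$ to $\delta$, and the usual reflection argument would give a contradiction.

For a mouse $K$, let
$$\mathcal I(K)=\{P: P\text{ is an iterate of }K,\ P\text{ lies in }K,\ \delta^P=\delta^K\}.$$
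By Fact 2, applied in $K$, this collection is directed.

Let $\mathcal J$ be any directed set of iterates of a mouse, with direct limit maps $i_{P\infty}$. For an ordinal $\xi$ put
$$\xi^*=\min\{i_{P\infty}(\xi):P\in\mathcal J\}.$$
If $Q$ is an iterate of $P$, then $i_{Q\infty}(\xi)\le i_{Q\infty}(i_{PQ}(\xi))=i_{P\infty}(\xi)$. So $i_{Q\infty}(\xi)=\xi^*$ for all sufficiently late $Q\in\mathcal J$. In particular, $\xi\mapsto\xi^*$ is strictly increasing.

For $x\ge_T M_1^\#$, let $\mathcal F_x$ be the set of iterates $P$ of $M_1$ that lie in $L[x]$ and satisfy $\delta^P\le\omega_1^{L[x]}$. Let $M_\infty$ be its direct limit. The next fact is not needed for Theorem A.

**Fact 3** (Steel and Schlutzenberg; [S2, Theorem 1.5 and §2]). Let $*$ be the map associated with $\mathcal F_x$.

(a) $M_\infty$ is an iterate of $M_1$ with Woodin cardinal $\omega_3^{L[x]}$.

(b) $M_\infty$ and $*$ are definable in $L[x]$ without parameters.

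(c) The direct limit $R$ of $\mathcal I(M_\infty)$ is an iterate of every member of $\mathcal I(M_\infty)$, and it lies in $M_\infty$. The map $*$ is the restriction of $i_{M_\infty R}$ to the ordinals. Moreover, $*\restriction\gamma\in M_\infty$ for every $\gamma<\delta^{M_\infty}$.

Let $\mathbb P^S$ be the finite support product of $\omega$ copies of $\mathbb B^S$. It is $\delta^S$-cc in $S$, by a lemma essentially due to Hjorth [F, Lemma 3.4]. It is also weakly homogeneous, since a permutation of coordinates makes the supports of any two conditions disjoint. The following construction is from [S1].

**Lemma 2.1.** *Let $x\ge_T M_1^\#$ and $P\in\mathcal F_x$. There are an iterate $S\in\mathcal F_x$ of $P$ and a real $y\ge_T x$ such that:*

1. *$L[y]$ is a $\mathbb P^S$-generic extension of $S$, and hence $\mathrm{HOD}^{L[y]}\subseteq S$;*
2. *$L[y]$ is a generic extension of $L[x]$ by a forcing of size $\omega_1^{L[x]}$;*
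3. *$\delta^S=\omega_1^{L[x]}=\omega_1^{L[y]}$ and $\tau(S)=\omega_3^{L[y]}$.*

*Proof.* By Fact 2, choose an iterate $S\in\mathcal F_x$ of $P$ over which $x$ is $\mathbb B^S$-generic. Then $S[x]=L[x]$.

Extend $x$ to a $\mathbb P^S$-generic sequence $y=\langle x,x_1,x_2,\dots\rangle$. This is possible in $V$ because $x^\#$ exists. Then $S[y]=L[y]$, which gives (1) and (2).

By the chain condition, the cardinals of $S$ from $\delta^S$ upward remain cardinals in $L[y]$. Since $\omega<\delta^S\le\omega_1^{L[x]}$, this gives (3). ∎

## 3. The branches collapse $\tau(K)$

**Lemma 3.1.** *Let $P,Q,R$ be mice lying in $W$, where $Q$ is an iterate of $P$ and $R$ is an iterate of $Q$. If $i_{PR}\restriction\delta^P\in W$, then $\mathcal T_{PQ}$ and $\mathcal T_{QR}$ belong to $W$ together with their final branches.*

*Proof.* By Fact 1(b), only final branches through maximal trees are in question. Consider the choices $(b,c)$ of final branches for the two trees such that
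$$i_b(\delta^P)=\delta^Q,\qquad i_c(\delta^Q)=\delta^R,\qquad (i_c\circ i_b)\restriction\delta^P=i_{PR}\restriction\delta^P.$$
For a tree that does not end in a maximal stage, we allow only its actual main branch.

The correct branches form such a pair. Suppose $(b,c)$ and $(b',c')$ are two such pairs. Both $i_c[\delta^Q]$ and $i_{c'}[\delta^Q]$ contain $i_{PR}[\delta^P]$, which is cofinal in $\delta^R$. So $c=c'$ by the zipper lemma. Then $i_b$ and $i_{b'}$ agree on $\delta^P$, so $b=b'$. The same argument gives uniqueness in every generic extension.

By $\Sigma^1_1$ absoluteness, such a pair exists in every $\mathrm{Col}(\omega,\delta^R)$-extension of $W$. Uniqueness and homogeneity put it in $W$. ∎

The next argument adapts the counting method in Hjorth's computation of the Woodin cardinal of the full direct limit of $M_1$ [H]. Compare also Fact 3(a).

**Proposition 3.2.** *Let $K$ be a mouse lying in $W$, and let $\delta=\delta^K$. Suppose $i_{KP}\restriction\delta\in W$ for every $P\in\mathcal I(K)$. Then $|\tau(K)|^W=|\delta|^W$.*

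*Proof.* Suppose $P,Q\in\mathcal I(K)$ and $Q$ is an iterate of $P$. By Lemma 3.1, the final branch of $\mathcal T_{PQ}$ is in $W$. The model $W$ recognizes it as the unique wellfounded one. So the whole system of maps $i_{PQ}\restriction\delta$ belongs to $W$.

Let $\nu$ be either $\delta$ or $\delta^{+K}$. We show that
$$|\nu^{+K}|^W=|\nu|^W.\tag{1}$$
The two instances of (1) together prove the proposition.

Fix $A\subseteq\delta$ with $K=L[A]$. Using Gödel pairing, regard each set of ordinals $B$ as coding a pair $(A_B,w_B)$, where $A_B$ is a set of ordinals and $w_B$ is a binary relation on ordinals. In $K$, choose sets $B_\alpha\subseteq\delta$ for $\alpha<\nu$ such that $A_{B_\alpha}=A$ and $w_{B_\alpha}$ is a wellorder of type $\alpha$.

By Fact 2 applied in $K$, there is a directed set $\mathcal J\subseteq\mathcal I(K)$ in $W$ with the following properties:

- $K\in\mathcal J$ and $|\mathcal J|^W\le|\nu|^W$;
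- for every $P\in\mathcal J$ and $\alpha<\nu$, the set $B_\alpha$ is $\mathbb C^Q$-generic over some iterate $Q\in\mathcal J$ of $P$.

Let $M$ be the direct limit of $\mathcal J$, and let $*$ be the associated map on ordinals. The ordinal $\delta^M$ is the direct limit of copies of $\delta$ under the maps $i_{PQ}\restriction\delta$. This system is in $W$, so
$$|\delta^M|^W\le|\nu|^W.\tag{2}$$

It remains to show that $\nu^{+K}\le\delta^M$. For a set of ordinals $B$ and ordinals $\mu,\lambda$, define
$$F(B,\mu,\lambda)=f(\operatorname{otp}(w_B)),$$
where $f$ is the least surjection of $\mu$ onto $\lambda$ in the canonical wellorder of $L[A_B]$. If the right side is undefined, let $F(B,\mu,\lambda)=0$. This definition is absolute to inner models containing $B$.

For $P\in\mathcal J\cup\{M\}$, let $\dot B$ name the $\mathbb C^P$-generic subset of $\delta^P$, and put
$$Z^P(\mu,\lambda)=\{\xi:\text{some condition in }\mathbb C^P\text{ forces }F(\dot B,\check\mu,\check\lambda)=\check\xi\}.$$
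This set is uniformly definable in $P$ from $\mu$ and $\lambda$. By the chain condition,
$$\operatorname{otp}Z^P(\mu,\lambda)<\delta^P.\tag{3}$$

Now fix $\xi<\lambda<\nu^{+K}$. There is $\alpha<\nu$ with $F(B_\alpha,\nu,\lambda)=\xi$. Choose $Q\in\mathcal J$ over which $B_\alpha$ is $\mathbb C^Q$-generic, and so late that
$$i_{Q\infty}(\xi,\nu,\lambda)=(\xi^*,\nu^*,\lambda^*).$$
By absoluteness of $F$, we have $\xi\in Z^Q(\nu,\lambda)$. Applying $i_{Q\infty}$ gives $\xi^*\in Z^M(\nu^*,\lambda^*)$.

Thus $*$ maps $\lambda$ into $Z^M(\nu^*,\lambda^*)$ in an order-preserving way. By (3), $\lambda<\delta^M$. Hence $\nu^{+K}\le\delta^M$, and (2) gives (1). ∎

## 4. Ordinal definable mice have large $\tau$

In this section, $\aleph_1,\aleph_2,\dots$ are computed in $V$. Let $N=L[N^-]$ be a proper class premouse with a unique Woodin cardinal $\delta^N<\aleph_1$. Call $N$ *correct* if
$$(N,\aleph_1,\aleph_2,\dots)\equiv(M_1,\aleph_1,\aleph_2,\dots).$$
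Every mouse with a countable Woodin cardinal is correct. Indeed, it has a common iterate with $M_1$ via countable trees, and the two iteration maps fix each $\aleph_n$.

Since $M_1^\#$ is sound and projects to $\omega$, every ordinal below $\tau(M_1)$ is definable in $M_1$ from finitely many of the $\aleph_n$. Evaluating these definitions in a correct $N$ gives an order-preserving map from $\tau(M_1)$ into $\tau(N)$. Therefore
$$\tau(N)\ge\tau(M_1)\quad\text{for every correct }N.\tag{4}$$

We need (4) with an iterate in place of $M_1$. Correctness is not first-order, so elementarity does not give this directly. We use finitely generated hulls instead.

**Lemma 4.1.** *Let $i:M_1\to S$ be an iteration map, let $\gamma<\delta^{M_1}$, and let $a\in i(M_1|\gamma)$. Then the derived ultrafilter*
$$U_a=\{X\in M_1: X\subseteq M_1|\gamma\text{ and }a\in i(X)\}$$
*belongs to $M_1$.*

*Proof.* Write $N_\alpha$ and $i_{\beta\alpha}$ for the models and maps along the main branch of $\mathcal T_{M_1S}$. We prove the statement for each $i_{0\alpha}$, for all $\gamma$ and $a$, by induction on $\alpha$.

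For $\alpha=0$, the ultrafilter is principal. At a limit, $a$ has a preimage in an earlier model, and that preimage has the same derived ultrafilter.

Suppose $N_\alpha=\operatorname{Ult}(N_\beta,E)$. Write $a=i_E(f)(s)$, where $s$ is a finite set of ordinals in the support of $E$ and $f\in N_\beta^-$ maps into $i_{0\beta}(M_1|\gamma)$.

By the closeness lemma [MS, Lemma 6.1.5], the component measure $E_s$ is definable from parameters over $N_\beta$. Hence $E_s\in N_\beta^-$. Choose $\gamma'<\delta^{M_1}$ with $(f,E_s)\in i_{0\beta}(M_1|\gamma')$. For $X\subseteq M_1|\gamma$ in $M_1$, put
$$X'=\{(g,u)\in M_1|\gamma': g\text{ is a function and }g^{-1}[X]\in u\}.$$
Then
$$a\in i_{0\alpha}(X)\iff f^{-1}[i_{0\beta}(X)]\in E_s\iff (f,E_s)\in i_{0\beta}(X').$$
So $U_a$ is definable in $M_1$ from the ultrafilter derived from $i_{0\beta}$ and $(f,E_s)$. That ultrafilter belongs to $M_1$ by induction. ∎

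**Lemma 4.2.** *Let $S$ be an iterate of $M_1$ with $\delta^S<\aleph_1$. If $N$ is correct and $N^-\in S$, then $\tau(N)\ge\tau(S)$.*

*Proof.* Let $i:M_1\to S$ be the iteration map and let $\delta=\delta^{M_1}$. By Fact 1(a), we can write $N^-=i(g)(a)$, where $g\in M_1$ has domain $M_1|\gamma$ for some $\gamma<\delta$.

Let $j:M_1\to\bar S=\operatorname{Ult}(M_1,U_a)$ be the ultrapower map. Let $\rho:\bar S\to S$ be the elementary factor map $[h]\mapsto i(h)(a)$. Then $\bar S$ is wellfounded and $N^-\in\operatorname{ran}\rho$. Since $\rho\circ j=i$ fixes each $\aleph_n$, so does $\rho$.

By Lemma 4.1, $\bar S$ is an internal ultrapower of $M_1$ by an ultrafilter on a set of size less than $\delta$. So $\bar S\subseteq M_1$ and $j(\delta)=\delta$. It follows that $\tau(\bar S)\le\tau(M_1)$.

Let $\bar N=L[\rho^{-1}(N^-)]$. The map $\rho\restriction\bar N:\bar N\to N$ is elementary and fixes each $\aleph_n$, so $\bar N$ is correct. By (4),
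$$\tau(\bar N)\ge\tau(M_1)\ge\tau(\bar S).$$
Applying $\rho$ gives $\tau(N)\ge\tau(S)$. ∎

**Proposition 4.3.** *For a cone of $y$, every correct $N$ with $N^-\in\mathrm{HOD}^{L[y]}$ satisfies $\tau(N)\ge\omega_3^{L[y]}$.*

*Proof.* Given $x\ge_T M_1^\#$, apply Lemma 2.1 with $P=M_1$ to obtain $S$ and $y\ge_T x$. If $N$ is correct and $N^-\in\mathrm{HOD}^{L[y]}$, then $N^-\in S$. By Lemma 4.2,
$$\tau(N)\ge\tau(S)=\omega_3^{L[y]}.$$
So the conclusion holds for Turing-cofinally many $y$.

The conclusion depends only on $L[y]$, and it can be read off from $y^\#$ and $M_1^\#$. It therefore defines a Turing-invariant projective set. By PD, this set contains a cone. ∎

## 5. Proofs of Theorems A and B

*Proof of Theorem A.* Let $x$ be in the cone of Proposition 4.3. Let $K$ be a mouse lying in $\mathrm{HOD}^{L[x]}$ with $\delta=\delta^K<\omega_3^{L[x]}$. Since $x^\#$ exists, $\delta$ is countable in $V$, so $K$ is correct. Hence
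$$|\tau(K)|^{L[x]}\ge\omega_3^{L[x]}>|\delta|^{L[x]}.$$
By Proposition 3.2, there is $P\in\mathcal I(K)$ with $i_{KP}\restriction\delta\notin L[x]$.

By Fact 1(b), $\mathcal T_{KP}$ must consist of a maximal tree $\mathcal T\in K$ followed by a branch that is not in $L[x]$. This branch is the only cofinal wellfounded branch of $\mathcal T$. We have $\delta(\mathcal T)=\delta^P=\delta$, and $\delta$ is regular in $K$. So $\mathcal T$ has length $\delta$.

Finally, suppose $\delta=\omega_2^{L[x]}$. Then the length of $\mathcal T$ has uncountable cofinality in $L[x]$, so any cofinal branch in $L[x]$ would be wellfounded. Hence there is none. ∎

*Proof of Theorem B.* Take $x\ge_T M_1^\#$ in the cone of Theorem A, and in a cone on which $\omega_2^{L[x]}$ is Woodin in $H=\mathrm{HOD}^{L[x]}$. Suppose $H=K[\Sigma_\kappa]$, with $K$ and $\kappa$ as in the statement.

If $\kappa>\delta^K$, then $H$ contains the correct branch of every normal tree in $K$ of length $\delta^K$. This contradicts Theorem A.

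If $\kappa\le\delta^K$, then every tree in $K|\kappa$ has its correct branch in $K$, so $H=K$. It therefore suffices to show that $H$ is not an iterate $K$ of $M_1$.

Suppose it is. Then $\delta^K=\omega_2^{L[x]}$, because $K$ has only one Woodin cardinal. The model $L[x]$ is generic over $H$ for the Vopěnka algebra of ordinal definable sets of reals. This algebra is $\omega_2^{L[x]}$-cc, since $L[x]$ satisfies CH. So $\tau(K)=\omega_4^{L[x]}$.

By Fact 3(a) and (b), $M_\infty$ is correct and lies in $K$. Lemma 4.2 gives
$$\tau(M_\infty)\ge\omega_4^{L[x]}.$$

On the other hand, let $R$ be as in Fact 3(c). Then $i_{M_\infty R}\restriction\delta^{M_\infty}\in L[x]$. By Lemma 3.1, the hypothesis of Proposition 3.2 holds for $M_\infty$ and $L[x]$. Since $\delta^{M_\infty}=\omega_3^{L[x]}$, we get $\tau(M_\infty)<\omega_4^{L[x]}$, a contradiction. ∎

**Remark (sharpness of Theorem A).** The last paragraph shows that $L[x]$ contains the correct branches for all trees on $M_\infty$ that belong to $M_\infty$ and have length at most $\delta^{M_\infty}$. So the bound $\delta^K<\omega_3^{L[x]}$ is optimal.

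Now let $L[y]$ be a $\mathrm{Col}(\omega,\omega_1^{L[x]})$-extension of $L[x]$. The same mouse has Woodin cardinal $\omega_2^{L[y]}$, and all these branches are in $L[y]$. So the hypothesis that $K$ lies in $\mathrm{HOD}$ cannot be dropped either.

## 6. HOD below $\boldsymbol\delta^1_2$

Write $\Delta_x=(\boldsymbol\delta^1_2)^{L[x]}$. Note that $\Delta_x\le\omega_2^{L[x]}$.

Fix a real $a$. An *$a$-invariant* is an ordinal-valued function $f$ on $\{x:a\le_T x\}$ such that $f(x)$ is defined in $L[x]$ from $a$ by a fixed formula. Thus $f(x)$ depends only on $L[x]$. All the games below are projective, because truth in $L[x]$ can be read off from $x^\#$. Part (1) of the next lemma is a standard boundedness argument.

**Lemma 6.1.** *Let $f$ be an $a$-invariant.*

1. *If $f(x)<\omega_1^{L[x]}$ on a cone, then $f$ is constant on a cone.*
2. *If $f(x)<\Delta_x$ on a cone, then on some cone $f(x)$ depends only on $\omega_1^{L[x]}$.*

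*Proof.* By enlarging $a$, we may assume that the hypothesis holds for all $x\ge_T a$. We use games in which I produces reals $u,w$ and II produces a real $v$. Put $x=a\oplus u\oplus w\oplus v$.

(1) Let I win if and only if $w$ codes a wellorder of length greater than $f(x)$.

Given a strategy $t$ for II, let I play $u=t$ together with a code $w\in L[a,t]$ for an ordinal above $f(a\oplus t)$. Then $L[x]=L[a,t]$, so I wins. Thus II has no winning strategy, and I has a winning strategy $\sigma$.

By $\Sigma^1_1$ boundedness, the ordinals played by $\sigma$ are bounded by some $\beta<\omega_1$. If II plays $v\ge_T a\oplus\sigma$, then $x\equiv_T v$, and so $f(v)<\beta$. By Turing determinacy and the countability of $\beta$, the function $f$ is constant on a cone.

(2) Let $R_w$ be the $\boldsymbol\Sigma^1_2$ binary relation coded by $w$. Let I win if and only if
$$L[x]\models\text{“}R_w\text{ is wellfounded and has rank greater than }f(x)\text{”}.$$
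Exactly as in (1), I has a winning strategy $\sigma$.

Let $R$ be the disjoint union, over all plays $v$ of II, of the relations $R_w$ produced by $\sigma$. Then $R$ is $\Sigma^1_2(\sigma)$, and it is wellfounded by Shoenfield absoluteness. For $x\ge_T a\oplus\sigma$, the play $v=x$ shows that $f(x)$ is less than the rank of $R$ in $L[x]$.

For an infinite ordinal $\kappa$, let $T_\kappa\in L[\sigma]$ be the Shoenfield tree for $R$ restricted to ordinals below $\kappa$. Its projection is contained in $R$, and so is wellfounded. The proof of the Kunen–Martin theorem [Mo, 2G.2] constructs from $T_\kappa$ a wellfounded relation whose rank $r_\kappa$ bounds the rank of this projection. That relation belongs to $L[\sigma]$ and has size at most $|\kappa|$ there. Hence $r_\kappa<\kappa^{+L[\sigma]}$. Let $h_\kappa$ be the $L[\sigma]$-least surjection of $\kappa$ onto $r_\kappa+1$.

Now let $x\ge_T a\oplus\sigma$ and $\kappa=\omega_1^{L[x]}$. In $L[x]$, the tree $T_\kappa$ projects onto $R$, so $f(x)<r_\kappa$. Let $g(x)$ be the least $\alpha<\kappa$ with $h_\kappa(\alpha)=f(x)$.

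The function $g$ is an $(a\oplus\sigma)$-invariant. By (1), it has a constant value $\alpha_0$ on a cone. On that cone,
$$f(x)=h_{\omega_1^{L[x]}}(\alpha_0).\qquad∎$$

Call $L[y]$ a *mild extension* of $L[x]$ if $y$ is a real, $L[y]$ is generic over $L[x]$ for a forcing of size at most $\omega_1^{L[x]}$, and $\omega_1^{L[y]}=\omega_1^{L[x]}$.

**Lemma 6.2.** *The following holds for a cone of $x$. If $L[y]$ is a mild extension of $L[x]$, $\xi<\Delta_x$, and $\varphi$ is a formula, then*
$$L[x]\models\varphi(\xi)\iff L[y]\models\varphi(\xi).$$

*Proof.* There are only countably many formulas, so it suffices to treat one $\varphi$.

Let $f(x)$ be the least $\xi<\Delta_x$ at which some mild extension changes the truth value of $\varphi(\xi)$. If there is none, let $f(x)=\Delta_x$. Using the forcing relation, $f(x)$ is definable in $L[x]$ without parameters.

Suppose the lemma fails for $\varphi$. By Turing determinacy, $f(x)<\Delta_x$ on a cone. By Lemma 6.1 and Turing determinacy, there is a smaller cone on which:

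- $f(x)$ depends only on $\omega_1^{L[x]}$;
- the truth value of $L[x]\models\varphi(f(x))$ is constant.

Take $x$ in this cone, and take a mild extension $L[y]$ that changes the truth value of $\varphi(f(x))$. The required generic exists in $V$, and we may assume $y\ge_T x$. Then $f(y)=f(x)$, so $L[x]$ and $L[y]$ agree on $\varphi(f(x))$. This is a contradiction. ∎

Some bound on $\xi$ is necessary. Robinson [R] showed that even Hechler forcing changes the theory of $L[x]$ with arbitrary ordinal parameters.

*Proof of Theorem C.* Let $x\ge_T M_1^\#$ be in the cone of Lemma 6.2. By Fact 3(b), $M_\infty\subseteq\mathrm{HOD}^{L[x]}$.

Suppose some subset of $\Delta_x$ belongs to $\mathrm{HOD}^{L[x]}\setminus M_\infty$. Let $A$ be the least such set in the canonical wellorder of $\mathrm{HOD}^{L[x]}$. Since $M_\infty$ is definable, there is a parameter-free formula $\varphi$ with
$$A=\{\xi<\Delta_x: L[x]\models\varphi(\xi)\}.$$
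For a mouse $S$, let $S\models\psi(\xi)$ express that every condition of $\mathbb P^S$ forces $\varphi(\check\xi)$.

Fix $\xi<\Delta_x$. Choose $P\in\mathcal F_x$ with $i_{P\infty}(\xi)=\xi^*$, and let $S$ and $y$ be given by Lemma 2.1. Then $i_{S\infty}(\xi)=\xi^*$, and $L[y]$ is a mild extension of $L[x]$. Using in turn Lemma 6.2, the homogeneity of $\mathbb P^S$, and the elementarity of $i_{S\infty}$, we get
$$\xi\in A\iff L[y]\models\varphi(\xi)\iff S\models\psi(\xi)\iff M_\infty\models\psi(\xi^*).$$

Since $\Delta_x<\omega_3^{L[x]}=\delta^{M_\infty}$, Fact 3(c) gives $*\restriction\Delta_x\in M_\infty$. Hence $A\in M_\infty$, a contradiction.

So the two models have the same subsets of each $\lambda\le\Delta_x$, and therefore the same $\lambda^+$. Since $M_\infty$ satisfies GCH and is contained in $\mathrm{HOD}^{L[x]}$, the last assertion of the theorem follows. ∎

## References

[F] I. Farah, *The extender algebra and $\Sigma^2_1$-absoluteness*, arXiv:1005.4193.

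[H] G. Hjorth, *A boundedness lemma for iterations*, J. Symbolic Logic 66 (2001).

[KMS] A. S. Kechris, D. A. Martin and R. M. Solovay, *Introduction to Q-theory*, in Cabal Seminar 79–81, Lecture Notes in Math. 1019, Springer, 1983.

[KS] J. Kruschewski and F. Schlutzenberg, *Analysis of HOD for admissible structures*, arXiv:2503.14458.

[KW] P. Koellner and W. H. Woodin, *Large cardinals from determinacy*, in Handbook of Set Theory, Springer, 2010.

[Mo] Y. N. Moschovakis, *Descriptive Set Theory*, 2nd ed., AMS, 2009.

[MS] W. J. Mitchell and J. R. Steel, *Fine Structure and Iteration Trees*, Lecture Notes in Logic 3, Springer, 1994.

[MuS] S. Müller and G. Sargsyan, *HOD in inner models with Woodin cardinals*, J. Symbolic Logic 86 (2021).

[R] C. Robinson, *Dominating reals and ordinal theories*, arXiv:2608.28871.

[S1] F. Schlutzenberg, *A long pseudo-comparison of premice in $L[x]$*, Notre Dame J. Formal Logic 59 (2018); arXiv:1510.01724.

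[S2] F. Schlutzenberg, *Local mantles of $L[x]$*, arXiv:2103.12925.

[S3] F. Schlutzenberg, *Full normalization for transfinite stacks*, arXiv:2102.03359.

[St] J. R. Steel, *An outline of inner model theory*, in Handbook of Set Theory, Springer, 2010.

[SW] J. R. Steel and W. H. Woodin, *HOD as a core model*, in Ordinal Definability and Recursion Theory: The Cabal Seminar, Volume III, Cambridge University Press, 2016.

[Z1] Y. Zhu, *Iterates of $M_1$*, arXiv:1705.10725.

[Z2] Y. Zhu, *The internal structure of $\mathrm{HOD}^{L[x]}$ up to its Woodin*, arXiv:1711.02007.
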